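\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\Mer}{\mathcal{M}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Loop}{\mathcal{L}}
\newcommand{\ep}{\epsilon}
\newcommand{\term}[1]{\textbf{#1}}

\begin{document}
\title{Closed Reeb Orbits at Infinity of Affine Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\subsection{Historical Background}

In 1984, Conley conjectured that every Hamiltonian diffeomorphism of a torus has infinitely many periodic points. Hingston \cite{Hi} proved this, and Ginzburg \cite{Gi} extended it to all closed symplectically aspherical manifolds. Calabi--Yau and negative monotone manifolds followed \cite{GG1,GG2}. These theorems cannot be obtained by counting generators, because Floer homology does not grow under iteration.

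The corresponding problem in contact geometry is to decide which closed contact manifolds have infinitely many simple closed Reeb orbits for \emph{every} contact form. Irrational ellipsoids show that some do not. In dimension three the number of simple orbits is two or infinite \cite{CHHL,Two}. Much less is known in higher dimensions. McLean \cite{Mc} and Hryniewicz and Macarini \cite{HM} obtain infinitely many orbits when symplectic or contact homology grows fast enough, and Fernandes and Pering \cite{FP} treat a class of cotangent bundles. Ginzburg, G\"urel and Macarini \cite{GGM} proved a contact Conley conjecture, with no homological growth, for prequantization bundles over aspherical manifolds, under conditions on the Chern class and the indices; see also \cite{GS}. They expected the conjecture to hold for a much larger class of contact manifolds. Their proof, however, depends on the circle action and on the free homotopy classes of the iterated fiber.

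We prove the conjecture for a class of contact manifolds which need have no circle action and are often simply connected. Let $X\subset\C^N$ be a smooth affine variety. Its intersection with a large sphere, with the field of complex tangencies, is a contact manifold called the \term{link at infinity}. Write $X=\Xb\setminus D$ with $\Xb$ smooth projective and $D$ a normal crossings divisor. The logarithmic Kodaira dimension satisfies $\bar\kappa(X)\geq 0$ if some positive multiple of $K_{\Xb}+D$ has a nonzero section.

\medskip
\noindent\textbf{Main Result.} \emph{Let $X$ be a smooth connected complex affine variety of dimension $n\geq 2$ such that $c_1(X)$ is torsion and $\bar\kappa(X)\geq0$. Then every contact form on the link at infinity of $X$ has infinitely many simple closed Reeb orbits.}
\medskip

There is no nondegeneracy or index assumption on the form, and no assumption on the shape of $X$ at infinity. The condition on $c_1$ holds for all smooth affine hypersurfaces and complete intersections, for complements of hypersurfaces in projective space and for contractible varieties. For all of these, a Reeb flow at infinity with finitely many simple orbits forces $X$ to be uniruled. The condition on $\bar\kappa$ cannot be dropped. The space $\C^n$ and the affine quadric, with the ellipsoids and Katok's Finsler metrics, are examples.

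The proof uses the ring structure of symplectic cohomology. We need a class $\theta\in SH^*(X)$ of nonnegative degree such that the action of $\theta^k$ grows linearly in $k$. A candidate is supplied by the log PSS construction of Ganatra and Pomerleano \cite{GP1,GP2}, which counts planes meeting a component of $D$ once. Two questions arise:

\medskip
\noindent 1. Why does this count define a cycle, when spheres may bubble off into $D$?\\
2. Why are its powers not boundaries?
\medskip

In \cite{GP1,GP2}, and in Pomerleano's work on log Calabi--Yau varieties \cite{Po}, such questions are handled under hypotheses on the pair $(\Xb,D)$ that control the spheres. We have no such control. Instead we keep the complex structure integrable near the pole, and regard meromorphic discs as a singular semi-infinite cycle in the loop space of $X$. We use semi-infinite maps and their fibre products in the form given by Lipyanskiy \cite{Li}. The singularities are described by a convergent version of Drinfeld's model for arc spaces \cite{Dr}. A purely algebraic cohomology theory built from loops with poles has been introduced by Budur \cite{Bu}; we do not use it.

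\subsection{An Outline of the Argument}

Section \ref{Setting} fixes the geometry. We use the hypothesis on $\bar\kappa$ to select a component $D_1$ of $D$, recall filtered symplectic cohomology, and state a structure theorem for the space of meromorphic discs.

In section \ref{Poles} we answer the first question. The discs whose pole drops in order have real codimension two, whatever spheres appear in the limit. Planes with a pole along $D_1$ therefore define a class $\theta$, and no virtual techniques are needed.

Sections \ref{Test} and \ref{Powers} answer the second question. We construct a small ball $Q$ in the loop space, of the opposite polarization, whose boundary meets no meromorphic disc. Intersection with $Q$ is a functional on the Floer complex. It vanishes on boundaries and on chains of small action, and it takes the value $1$ on $\theta^k$.

In section \ref{Exist} we deduce the main result. If there are finitely many simple orbits, then some power of $\theta$ is carried by a symplectically degenerate maximum, and such an orbit forces infinitely many others. Two appendices contain the proofs of the structure theorem and of this last implication.

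\section{The Geometric Setting}
\label{Setting}

Throughout, $X$ satisfies the hypotheses of the main result.

\subsection{A Compactification}

By resolution of singularities we may assume that $D=\bigcup D_j$ has simple normal crossings and supports a very ample divisor $A=\sum a_jD_j$ with all $a_j>0$ (see \cite[Section 4]{Se}). Embed $\Xb$ in $\C P^N$ so that $A$ is cut out by the hyperplane at infinity. On $X=\Xb\cap \C^N$ put
$$\psi=\log(1+|x|^2),\qquad \lambda=-\frac{1}{4\pi}\,d\psi\circ i,\qquad \omega=d\lambda,\qquad W_R=\{\psi\leq R\}.$$
Thus $\omega$ is the Fubini--Study form, and the link at infinity is $(\partial W_R,\ker\lambda)$ for $R$ large. The link does not depend on the embedding. Indeed, by the curve selection lemma the functions $|x|^2$ of two embeddings have no opposite gradients near infinity, so Gray's theorem applies to their convex combinations.

Fix a smooth nowhere vanishing section of some power $K_X^{\otimes m}$. Let $mb_j$ be its winding number around $D_j$, measured in a local frame of $m(K_{\Xb}+D)$. Writing $\equiv$ for equality in $H^2(\Xb;\Q)$, we have $K_{\Xb}+D\equiv\sum b_jD_j$.

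\begin{lemma}\label{divisor}
After renumbering, $b_1\geq 0$ and there is an effective $\Q$-divisor $E\equiv K_{\Xb}+D$ whose support does not contain $D_1$.
\end{lemma}
\begin{proof}
Since $\bar\kappa(X)\geq0$, there is an effective $\Q$-divisor $E_0\equiv K_{\Xb}+D$. Let $e_j\geq0$ be the coefficient of $D_j$ in $E_0$, and let $B=E_0-\sum b_jD_j\equiv 0$.

Suppose that $b_j>e_j$ for some $j$. Take $E=E_0+tB$ with the largest $t\geq0$ for which this is effective. Then some $D_j$ with $b_j>e_j\geq 0$ has coefficient zero in $E$.

Otherwise $B$ is effective and cohomologically trivial, so $B=0$ and all $b_j=e_j\geq0$. Take $E=E_0+t(A'-A)$, where $A'$ is a general hyperplane section and $t$ is again maximal.
\end{proof}

From now on $a=a_1$ and $d=2b_1\geq0$.

\begin{lemma}\label{bounded}
There are constants $R_0$ and $C$ such that $\psi$ has no critical value in $[R_0,\infty)$ and the backward Liouville flow takes all of $X$ into $W_{R_0}$ in time $\log C$.
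\end{lemma}
\begin{proof}
The function $e^{-\psi}$ is real analytic on $\Xb$ and its zero set is $D$. The \L ojasiewicz gradient inequality gives $|\nabla e^{-\psi}|\geq c\,e^{-\vartheta\psi}$ near $D$, with $\vartheta<1$. Hence $|\nabla\psi|\geq c\,e^{(1-\vartheta)\psi}$ when $\psi\geq R_0$. The Liouville field is a constant multiple of $\nabla\psi$. The time in question is therefore at most a constant times $\int_{R_0}^\infty e^{-2(1-\vartheta)\psi}d\psi$.
\end{proof}

Let $\Xh$ be the completion of $W_{R_0}$. For $W\subset \Xh$, let $cW$ be its image under the Liouville flow for time $\log c$. The lemma identifies $X$ with an open subset of $\Xh$ contained in $CW_{R_0}$.

\subsection{Filtered Symplectic Cohomology}

We use $\Z_2$ coefficients. Our conventions are $dH=\omega(\cdot,X_H)$ and
$$\Act_H(x)=\int_{\R/\Z}x^*\lambda-H\,dt .$$
The action increases with $s$ along solutions of $\partial_su+J(\partial_tu-X_H)=0$. Inputs are at $s=+\infty$ and outputs at $s=-\infty$, so the differential lowers action. The degree of an orbit is $n-\mu_{CZ}\in\Q$, computed with the chosen section of $K_X^{\otimes m}$.

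On a surface $\Sigma$ we use the equation $(du-X_H\otimes\beta)^{0,1}=0$ with $H\geq0$ and $d\beta\leq0$, and on cylinders also monotone homotopies of Hamiltonians. We call such data \term{monotone}. The energy then satisfies
\begin{equation}\label{energy}
0\leq \En(u)\leq\int_{\partial\Sigma}u^*\lambda-H(u)\beta .
\end{equation}
Whenever we count solutions, we add small compactly supported perturbations of the Hamiltonian term and of $J$, depending on the domain. They make the relevant orbits nondegenerate and the moduli spaces regular. The resulting error in \eqref{energy} is arbitrarily small and we suppress it. Endpoints of action intervals are moved slightly off the spectrum when necessary.

By a \term{domain} we mean a compact region $W\subset\Xh$ whose boundary meets each trajectory of the Liouville flow through $\partial W_{R_0}$ once and transversely. Up to sign, every contact form on the link is $\lambda|_{\partial W}$ for some domain. Let $SH^{(b,T)}(W)$ be the direct limit of $HF^{(b,T)}(H)$ over the Hamiltonians which are linear at infinity and nonpositive on $W$. We use the following standard facts \cite{Se,CO}.

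\medskip
\noindent\textbf{Property 1.} For $b<0<T$ this group is independent of $b$, and we denote it by $SH^{<T}(W)$. Its limit as $T\to\infty$ is a graded ring $SH^*(X)$, independent of $W$. The product comes from maps $SH^{<T}(W)\otimes SH^{<T'}(W)\to SH^{<T+T'}(W)$.

\medskip
\noindent\textbf{Property 2.} An inclusion $W'\subset W$ induces a restriction map $SH^{<T}(W)\to SH^{<T}(W')$, and $SH^{<cT}(cW)=SH^{<T}(W)$. These are functorial and compatible with the maps to $SH^*(X)$. For $c>1$, restriction from $W$ to $c^{-1}W$ is the natural map $SH^{<T}(W)\to SH^{<cT}(W)$.

\begin{definition}
For $\xi\in SH^*(X)$, let $\tau(\xi,W)$ be the infimum of those $T>0$ for which $\xi$ is in the image of $SH^{<T}(W)$.
\end{definition}

Thus $\tau$ is monotone and homogeneous in $W$, and subadditive under products. We want to compute it inside $X$, with the integrable structure at infinity. The following is a form of the integrated maximum principle of \cite{AS}.

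\begin{lemma}\label{escape}
Suppose that $J=i$ and $H=0$ near $\partial W_R$, that the data are monotone outside $W_R$, and that a solution $u$ is transverse to $\partial W_R$. Then no component of the preimage of the closed exterior of $W_R$ is a compact surface with boundary lying in the interior of the domain.
\end{lemma}
\begin{proof}
Along the boundary of such a component $\Sigma$, the map $u$ is holomorphic and the outward normal derivative of $\psi\circ u$ is negative. Hence $\int_{\partial\Sigma}u^*\lambda<0$, contradicting \eqref{energy}.
\end{proof}

\begin{definition}
A \term{step Hamiltonian} for $W_R$ is a function $H\geq0$ on $X$ which vanishes on $W_R$ and equals a constant $H_\infty$ outside a compact set.
\end{definition}

For $b>-H_\infty$ we define $HF^{(b,T)}(H)$ in $X$, taking $J=i$ outside a compact set. Trajectories stay in a compact set because $\psi$ is plurisubharmonic.

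\begin{lemma}\label{step}
For $R\geq R_0$, the group $SH^{(b,T)}(W_R)$ is the direct limit of $HF^{(b,T)}(H)$ over step Hamiltonians for $W_R$. This identification respects products and restriction maps.
\end{lemma}
\begin{proof}
Extend $H$ to $\Xh$ by $H_\infty$. Add a convex function of the radial coordinate which vanishes on $2CW_{R_0}$ and is linear at infinity. If $H_\infty$ is large compared with its slope, all the new orbits have action below $b$. The Hamiltonians so obtained are cofinal.

Choose $R'$ so that the data on $X$ are trivial near $\partial W_{R'}$ and beyond. Apply lemma \ref{escape} at this level, after subtracting the constant $H_\infty$. It shows that the trajectories, continuation cylinders and pairs of pants between the remaining orbits stay in $W_{R'}$.
\end{proof}

\subsection{Meromorphic Discs}

Let $\Delta$ be the closed unit disc, with coordinate $z=e^{-2\pi(s+it)}$, $s\geq0$. Boundary loops are oriented by $t$. Split
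$$L^2_2(\partial\Delta,\C)=\Hol\oplus\Hol_-$$
into the closed spans of the nonnegative and the negative powers of $z$, with projections $\Pi^\pm$. Then $\Hol$ is a Banach algebra of holomorphic functions. Let $\Loop$ be the manifold of $L^2_2$ loops in $X$. A complex trivialization of $TX$ along a loop identifies the tangent space of $\Loop$ there with $\Hol^n\oplus\Hol_-^n$. The next definition is that of \cite{Li}.

\begin{definition}
A holomorphic map $\sigma:P\to\Loop$ from a separable complex Hilbert manifold is \term{semi-infinite} if $\Pi^+\circ D\sigma$ is Fredholm and $\Pi^-\circ D\sigma$ is compact. Its \term{index} is the complex index of $\Pi^+\circ D\sigma$.
\end{definition}

A change of trivialization shifts all indices at a given loop by the same integer. We may therefore compare indices at nearby loops.

\begin{definition}
For $l\geq0$, let $\Mer_l$ be the set of maps $u:\Delta\setminus 0\to X$ with $z^lu\in\Hol^N$, topologized as a subset of $z^{-l}\Hol^N$. Put $\Mer_{-1}=\emptyset$. Elements of these sets are \term{meromorphic discs}.
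\end{definition}

A disc $u\in\Mer_l\setminus\Mer_{l-1}$ extends to the map $[z^l:z^lu]$ from $\Delta$ to $\Xb$, which depends holomorphically on $u$. Its orders of contact $w_j$ with the $D_j$ are upper semicontinuous and satisfy $\sum a_jw_j=l$. Hence they are locally constant on $\Mer_l\setminus\Mer_{l-1}$.

Let $\Gamma_u$ be the space of holomorphic sections of $u^*T\Xb(-\log D)$ with boundary values in $L^2_2$. Since the contact orders are constant, any submanifold of $\Mer_l\setminus\Mer_{l-1}$ has its tangent space at $u$ inside $\Gamma_u$. By the index of $\Gamma_u$ we mean that of the Fredholm operator $\Pi^+|_{\Gamma_u}$. The following is proved in section \ref{Charts}.

\begin{theorem}\label{structure}
The set $\Mer_l$ is covered by countably many complex Hilbert submanifolds, called strata, whose boundary values are semi-infinite, such that:\\
1. Each stratum lies either in $\Mer_{l-1}$ or in $\Mer_l\setminus\Mer_{l-1}$. In the second case its index at $u$ is at most the index of $\Gamma_u$.\\
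2. If $u_\nu\in\Mer_l\setminus\Mer_{l-1}$ converge to $u\in\Mer_{l-1}$, then $u$ lies in a stratum whose index is strictly less than that of $\Gamma_{u_\nu}$ for infinitely many $\nu$.
\end{theorem}

\section{Floer Cycles with Poles}
\label{Poles}

Let $\Sigma$ be a sphere with one output end and $k$ distinct marked points. Let $\beta$ be a one-form which equals $dt$ on the end, vanishes near the marked points, and has $d\beta\leq0$. Let $H$ be a step Hamiltonian. On small discs around the marked points we take $J=i$ and make no perturbation.

\begin{definition}
A \term{solution with $k$ poles} is a solution $u:\Sigma\to\Xb$ which meets $D$ only at the marked points, and at each of them crosses $D_1$ transversely, away from the other components of $D$.
\end{definition}

The integral of $\lambda$ around a pole tends to $a$. So a solution with output $x$ has energy at most $ka-\Act_H(x)$. The linearized equation is a Cauchy--Riemann operator on $u^*T\Xb(-\log D)$. This bundle has Chern number $-kb_1$ relative to our section of $K_X^{\otimes m}$, so the moduli space has dimension $\deg x-kd$.

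Fix $b<0$ and $T>ka$, and assume that $H_\infty>ka-b+1$.

\begin{lemma}\label{compact}
Let $u_\nu$ be solutions with $k$ poles, for convergent data, whose outputs have action greater than $b$. Then a subsequence converges on the complement of the marked points as maps to $X$, up to breaking on the end.
\end{lemma}
\begin{proof}
The data extend to $\Xb$. By Gromov compactness a subsequence converges, away from a finite set, to a solution $u:\Sigma\to\Xb$. Near $D$ the equation says that $u$ is holomorphic. So either $u(\Sigma)\subset D$ or $u^{-1}(D)$ is discrete.

Suppose that $u(\Sigma)\subset D$. Take a circle on the end which avoids the finite set, and let $\Sigma'$ be the compact surface it bounds. For large $\nu$ the action of $u_\nu$ on this circle is
$$ka-\int_{\Sigma'}u_\nu^*\omega-H_\infty .$$
The form $u_\nu^*\omega$ is uniformly bounded below. It is eventually nonnegative outside any neighborhood of the finite set, because $u_\nu$ is holomorphic there. So this action is eventually less than $ka-H_\infty+1<b$. This is impossible, since the output has still smaller action.

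Thus $u^{-1}(D)$ is discrete. Around any unmarked point there is a small circle on which $u_\nu$ converges in $X$. The maximum principle for $\psi$ keeps $u_\nu$ in a compact subset of $X$ inside that circle, and exactness rules out bubbles. The maximum principle also confines $u_\nu$ on the end, where ordinary Floer compactness applies.
\end{proof}

On the disc around a marked point the $u_\nu$ now converge in $\Mer_a$. If the limit is not in $\Mer_{a-1}$, then it has the same contact orders and the convergence takes place in $\Xb$.

\begin{lemma}\label{nodrop}
For generic data, no limit in $\Mer_{a-1}$ occurs in a moduli space of dimension at most one. The same holds for parametrized moduli spaces of dimension at most one.
\end{lemma}
\begin{proof}
Remove the discs around the marked points. The solutions on the remaining surface map to $\Loop^k$ by restriction. By elliptic boundary theory, the derivative of this map is Fredholm after $\Pi^-$ and compact after $\Pi^+$. Its fibre product with any $k$ semi-infinite maps is therefore a Fredholm problem, and the indices add.

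Now let the perturbation vary. Then the restriction map has dense range. Indeed, an element of the annihilator gives a solution of the adjoint equation which vanishes on an open set, and it is zero by unique continuation. A range which is both dense and closed is everything; compare \cite[Sections 4 and 5]{Li}. By the Sard--Smale theorem, generic data make all the countably many fibre products with strata regular.

Suppose that a limit lies in $\Mer_{a-1}$ at some marked points. Use the strata from part 2 of theorem \ref{structure} at those points, and the original condition at the others. The limit then belongs to a regular moduli space whose real dimension is smaller by at least two. Breaking only lowers the dimension further. Such a space is empty.
\end{proof}

\begin{theorem}\label{classes}
Counting rigid solutions with $k$ poles defines a class $\theta_k(H)\in HF^{(b,T)}(H)$ of degree $kd$. These classes are preserved by continuation maps. They define $\theta_{k,R}\in SH^{<T}(W_R)$, compatible with restriction, and $\theta_{k,R}=(\theta_{1,R})^k$.
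\end{theorem}
\begin{proof}
By lemmas \ref{compact} and \ref{nodrop}, the rigid moduli spaces are finite and the ends of the one-dimensional ones are broken Floer trajectories. So the count is a cycle. The choices of marked points and of $\beta$ form a connected space, and parametrized moduli spaces show that the class is independent of them.

Gluing on a continuation cylinder proves the second assertion. A step Hamiltonian for $W_R$ is also one for any smaller $W_{R'}$, which gives compatibility with restriction. Gluing $k$ surfaces with one pole to a pair of pants with $k$ inputs gives $\theta_1(H)^k=\theta_k(kH)$.

In these gluing arguments we must check that no piece carrying a pole falls into $D$ as the necks become long. The proof of lemma \ref{compact} would bound the action on the adjacent neck, and then the action of the final output would be at most $ka-H_\infty+1<b$. For the product, the inputs are taken in intervals whose lower endpoint is less than $b-kT$. This is allowed once $H_\infty$ is large.
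\end{proof}

Let $\theta\in SH^d(X)$ be the common image of the classes $\theta_{1,R}$.

\section{A Test Chain}
\label{Test}

Fix $k\geq1$. Choose a point of $D_1$ which lies neither on the divisor $E$ of lemma \ref{divisor} nor on another $D_j$. Take a coordinate polydisc $U\subset\Xb$ centered there and disjoint from $E$, with $D\cap U=\{y_1=0\}$. For $\phi\in L^2_2(\partial\Delta,\C^n)$ near the constant $c_0=(\log\ep,0,\dots,0)$, put
$$\gamma_\phi=(z^ke^{\phi_1},\phi_2,\dots,\phi_n).$$
This is a holomorphic chart of $\Loop$. Its derivative is given by the frame $y_1\partial_1,\partial_2,\dots,\partial_n$ of $T\Xb(-\log D)|_U$.

If $c\in\Hol^n$, then $\gamma_c$ bounds a meromorphic disc $u_c$ in $U$ with a pole of order $ka$, and $\int_{\gamma_c}\lambda=ka-\int u_c^*\omega$. We take $\ep$ and the chart so small that all its loops satisfy $\int\lambda>2ka/3$.

\begin{definition}
For $c\in\Hol^n$ near $c_0$ and small $\varrho>0$, the \term{test chain} is
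$$Q=\{\gamma_{c+\phi}:\ \phi\in\Hol_-^n,\ \|\phi\|\leq\varrho\}.$$
Its boundary $\partial Q$ is the subset where $\|\phi\|=\varrho$.
\end{definition}

\begin{lemma}\label{isolate}
For generic $c$ and all but countably many small $\varrho$, no meromorphic disc, of any pole order, has its boundary on $\partial Q$.
\end{lemma}
\begin{proof}
Let $u$ be a meromorphic disc with boundary in the chart. Close it up to a sphere $\bar u$ with a disc in $U$. Use our frame to extend $u^*T\Xb(-\log D)$ trivially over $|z|\geq1$, obtaining a bundle $V$ on $\C P^1$. The kernel and cokernel of $\Pi^+|_{\Gamma_u}$ are $H^0$ and $H^1$ of $V(-1)$. Hence the index of $\Gamma_u$ is
$$\deg V=-(K_{\Xb}+D)\cdot\bar u=-E\cdot\bar u\leq0 .$$
The inequality holds because $u$ is holomorphic, $E$ is effective and $E\cap U=\emptyset$.

By part 1 of theorem \ref{structure}, applied for every $l$, these discs are covered by countably many manifolds on which $u\mapsto\Pi^+\phi(u)$ is Fredholm of nonpositive index. Let $c$ be a common regular value. Then only countably many meromorphic discs have $\Pi^+\phi(u)=c$. Choose $\varrho$ different from all the corresponding numbers $\|\Pi^-\phi(u)\|$.
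\end{proof}

\begin{lemma}\label{one}
Let $\varrho$ be small, and let $z_1,\dots,z_k$ be distinct and sufficiently close to $0$. Then exactly one holomorphic disc with $k$ poles, located at the $z_j$, has boundary in $Q$. It is regular, and its boundary is not on $\partial Q$.
\end{lemma}
\begin{proof}
For such a disc $u$, the map $\prod(z-z_j)^a\cdot(1,u)$ from $\Delta$ to $\C^{N+1}$ is holomorphic. On $\partial\Delta$ it is close to $z^{ka}(1,u_c)$, which has no zeros on $\Delta$. By the maximum principle $u$ is uniformly close to $u_c$ in $\C P^N$, so its image lies in $U$.

Thus $u=\big(\prod(z-z_j)\,e^{g_1},g_2,\dots,g_n\big)$ with $g\in\Hol^n$. Its boundary is $\gamma_{g+\phi}$, where
$$\phi=\Big(\sum_j\log(1-z_j/z),0,\dots,0\Big)\in\Hol^n_- .$$
We have $\|\phi\|<\varrho$ when the $z_j$ are small, and the boundary condition says exactly that $g=c$.
\end{proof}

Fix $c$ and $\varrho$ as in these two lemmas. Although $Q$ is not compact, it gives a compact boundary condition.

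\begin{lemma}\label{collar}
Let $u_\nu$ be uniformly bounded holomorphic maps from a fixed collar of $\partial\Delta$ to $X$, with boundary values in $Q$. Then a subsequence of the boundary values converges in $L^2_2$.
\end{lemma}
\begin{proof}
The boundary values $\gamma_{c+\phi_\nu}$ are bounded in $L^2_2$, so the $u_\nu$ are equicontinuous up to $\partial\Delta$. Hence the $\phi_\nu$ extend to uniformly bounded holomorphic functions on a fixed annulus $r\leq|z|<1$. The coefficient of $z^{-j}$ in $\phi_\nu$ is then $O(r^j)$, uniformly in $\nu$, and $\phi_\nu$ has no other coefficients.
\end{proof}

\section{The Powers of $\theta$}
\label{Powers}

\subsection{Long Cylinders}

We now pass from meromorphic discs to solutions of Floer's equation. It is essential that the constants below do not depend on the Hamiltonian.

\begin{lemma}\label{avoid}
Given $\En_0$, there are $\Lambda>1$ and $R_1$ with the following property. Let $H$ be a step Hamiltonian for $W_R$ with $R\geq R_1$, and let $\chi(s)\geq 0$ be nonincreasing. Suppose $u:[0,\Lambda]\times S^1\to X$ solves
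$$\partial_su+i\big(\partial_tu-\chi(s)X_H\big)=0,$$
has energy at most $\En_0$, and has $u(0,\cdot)\in Q$. Then $u([0,1]\times S^1)\subset W_R$ and $u(0,\cdot)\notin\partial Q$.
\end{lemma}
\begin{proof}
Consider a sequence of counterexamples with $\Lambda,R\to\infty$. Put $f=\psi\circ u$, and lower $R$ slightly to a regular value of $f$. By lemma \ref{escape}, every component of $\{f\geq R\}$ reaches $s=\Lambda$. Fix $l\geq1$. We claim that eventually $f<R$ on $[0,l+1]\times S^1$. Below, $C_l$ denotes constants depending only on $l$, $Q$ and $\En_0$.

Let $v=\min(f,R)\geq0$. The map $u$ is holomorphic on $\{f<R\}$, so the Laplacian of $v$ is a difference $\mu_+-\mu_-$ of positive measures. Here $\mu_+=4\pi u^*\omega|_{\{f<R\}}$ has mass at most $4\pi\En_0$, and $\mu_-$ is supported on $\{f=R\}$. The mean $\bar v(s)=\int v(s,t)dt$ satisfies
$$0\leq\bar v(s)=\bar v(0)+s\,\bar v'(0)+\int_{[0,s]\times S^1}(s-s')\,d(\mu_+-\mu_-)(s',t).$$
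Both $\bar v(0)$ and $\bar v'(0)=4\pi\int u(0,\cdot)^*\lambda$ are bounded on $Q$. Therefore $\bar v\leq C_l$ on $[0,l+4]$. Taking $s=l+4$ gives $\mu_-([0,l+3]\times S^1)\leq C_l$.

Let $\zeta(s)$ be a cutoff function supported in $(l,l+3)$ and equal to $1$ on $[l+1,l+2]$. Since $0\leq v\leq R$,
$$\int\zeta\,|\nabla v|^2=\frac12\int \zeta''v^2-\int\zeta v\,d(\mu_+-\mu_-)\leq C_lR .$$
Suppose that $f\geq R$ somewhere in $s\leq l+1$. Then $v$ takes the value $R$ on every circle with $l+1\leq s\leq l+2$. Its mean on that circle is at most $C_l$, so the left side is at least $(R-C_l)^2$. This is false for large $R$, which proves the claim.

The first conclusion thus holds eventually, so the boundary values lie on $\partial Q$. On $[0,l+1]\times S^1$ the function $f\geq0$ is subharmonic with bounded means. It is therefore bounded on $s=l$, and hence on $[0,l]\times S^1$. A subsequence converges to a holomorphic map $\Delta\setminus0\to X$ of area at most $\En_0$. By removal of singularities in $\Xb$, this is a meromorphic disc. By lemma \ref{collar} its boundary lies on $\partial Q$, contradicting lemma \ref{isolate}.
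\end{proof}

\subsection{Pairing with the Test Chain}

\begin{lemma}\label{pairing}
Given $T>ka$, for all sufficiently large $R$ the class $\theta_{k,R}\in SH^{<T}(W_R)$ is not in the image of $SH^{<ka/2}(W_R)$.
\end{lemma}
\begin{proof}
Apply lemma \ref{avoid} with $\En_0=T+1$ and take $R\geq R_1$. Let $H$ be any step Hamiltonian for $W_R$ with $H_\infty>ka+2$. By lemma \ref{step}, it suffices to find a linear functional $I$ on $HF^{(-1,T)}(H)$ which vanishes on classes of action below $ka/2$ and has $I(\theta_k(H))=1$.

All the domains below contain $[0,\Lambda]\times S^1$, and we make no perturbation there. Lemma \ref{avoid} then applies as stated. Solutions avoid $\partial Q$ and are holomorphic and bounded on $[0,1]\times S^1$. Lemma \ref{collar} gives compactness at the boundary. The boundary condition is $\Pi^+\phi=c$, so the problems are Fredholm. Regularity is obtained by perturbing in $s>\Lambda$.

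Let $I(x)$ count rigid Floer half-cylinders $u:[0,\infty)\times S^1\to X$ with input $x$ and $u(0,\cdot)\in Q$. Since $H$ vanishes along the loops in $Q$, the action exceeds $2ka/3$ along such a half-cylinder. So $I(x)=0$ when $\Act_H(x)\leq ka/2$, and breaking occurs only at orbits in our action interval. The maximum principle and exactness give compactness in the interior. The one-dimensional moduli spaces show that $I$ vanishes on boundaries.

To evaluate $I$, fix a nonincreasing function $\chi$ with $\chi=1$ for $s\leq-1$ and $\chi=0$ for $s\geq0$. Choose the points $z_j$ of lemma \ref{one} in the region $s>\Lambda+2$. For $L\geq0$, consider solutions on $\Delta$ with $\beta=\chi(s-L)dt$, with $k$ poles at the points $e^{-2\pi L}z_j$, and with boundary in $Q$. Their energy is at most $ka$.

For bounded $L$, a limit of such solutions cannot lie in $D$, because it stays in $W_R$ near $\partial\Delta$. As $L\to\infty$, the piece carrying the poles cannot fall into $D$ either, because the action along the neck exceeds $2ka/3$. So the proofs of lemmas \ref{compact} and \ref{nodrop} apply.

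The one-dimensional parametrized moduli space therefore has only two kinds of ends. At $L=0$ there is the single disc of lemma \ref{one}. At $L=\infty$ there are the broken solutions counted by $I(\theta_k(H))$. Hence $I(\theta_k(H))=1$.
\end{proof}

\subsection{Linear Growth of the Action}

\begin{theorem}\label{growth}
For every domain $W$ there is $c_W>0$ such that $\tau(\theta^k,W)\geq c_Wk$ for all $k\geq1$. In particular, $\theta$ is not nilpotent.
\end{theorem}
\begin{proof}
By monotonicity and homogeneity, it is enough to prove that $\tau(\theta^k,W_{R_0})\geq ka/(2C)$. Suppose not. Then there are $\eta\in SH^{<ka/(2C)}(W_{R_0})$ and $T_0>ka$ such that $\theta_{k,R_0}=\eta$ in $SH^{<T_0}(W_{R_0})$.

For every $R\geq R_0$, lemma \ref{bounded} gives
$$C^{-1}W_R\subset W_{R_0}\subset W_R\subset CW_{R_0}.$$
Regard $\eta$ as an element of $SH^{<ka/2}(CW_{R_0})$, and let $\eta_R$ be its restriction to $W_R$. The class $\theta_{k,R}-\eta_R\in SH^{<T_0}(W_R)$ restricts to zero on $W_{R_0}$, and hence on $C^{-1}W_R$. By Property 2, $\theta_{k,R}=\eta_R$ in $SH^{<CT_0}(W_R)$. The number $CT_0$ does not depend on $R$, so this contradicts lemma \ref{pairing}.
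\end{proof}

\section{The Existence of Infinitely Many Closed Orbits}
\label{Exist}

Let $W$ be a domain with radial coordinate $r$. Let $\gamma$ be an isolated closed Reeb orbit on $\partial W$, possibly multiply covered, with period $\ell(\gamma)$ and mean index $\hat\mu(\gamma)$. It gives a circle of $1$-periodic orbits of a convex Hamiltonian $h(r)$, at the level where $h'=\ell(\gamma)$. Denote the local Floer cohomology of this circle by $SH^*(\gamma)$.

If there are finitely many simple orbits, then $SH^{(\ell-\delta,\ell+\delta)}(W)$ is, for small $\delta$, the sum of the groups $SH^*(\gamma)$ with $\ell(\gamma)=\ell$ \cite{Mc}. By the index inequality of \cite{SZ}, $SH^*(\gamma)$ is supported in degrees
\begin{equation}\label{support}
-\hat\mu(\gamma)\leq *\leq-\hat\mu(\gamma)+2n,
\end{equation}
and an endpoint can occur only if all Floquet multipliers of $\gamma$ equal $1$.

\begin{definition}
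The orbit $\gamma$ is a \term{symplectically degenerate maximum} if $SH^{-\hat\mu(\gamma)}(\gamma)\neq0$.
\end{definition}

The name is the customary one, although with our signs the Hamiltonian has a minimum. The following statement is proved in section \ref{SDM}.

\begin{lemma}\label{gap}
Suppose that $\partial W$ has finitely many simple closed orbits and that $\gamma$ is a symplectically degenerate maximum of period $\ell$. Then for every $\ep>0$ and all sufficiently large $k$, the interval $(k\ell,k\ell+\ep]$ contains the period of a closed orbit.
\end{lemma}

\begin{theorem}\label{main}
Let $X$ be a smooth connected complex affine variety of dimension $n\geq2$ such that $c_1(X)$ is torsion and $\bar\kappa(X)\geq0$. Then every contact form on its link at infinity has infinitely many simple closed Reeb orbits.
\end{theorem}
\begin{proof}
Realize the form on $\partial W$ and assume that it has finitely many simple orbits. We first find a symplectically degenerate maximum, by a subadditivity argument like the one in \cite{GG2}.

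The sequence $\tau_k=\tau(\theta^k,W)$ is subadditive. Hence $\tau_k/k$ converges to $\tau_\infty=\inf_k\tau_k/k$, and $\tau_\infty>0$ by theorem \ref{growth}. By the definition of $\tau_k$, there is an orbit $\gamma_k$ of period $\tau_k$ with $SH^{kd}(\gamma_k)\neq0$. Put $\sigma_k=-\hat\mu(\gamma_k)/\tau_k$. Then \eqref{support} reads
$$0\leq kd-\sigma_k\tau_k\leq2n,$$
so $\sigma_k\to d/\tau_\infty$. But $\sigma_k$ depends only on the simple orbit underlying $\gamma_k$, so it takes finitely many values. Thus $\sigma_k=d/\tau_\infty$ for large $k$. Since $d\geq0$,
$$kd-\sigma_k\tau_k=\frac{d}{\tau_\infty}\,(k\tau_\infty-\tau_k)\leq0 .$$
It follows that $kd=-\hat\mu(\gamma_k)$, so $\gamma_k$ is a symplectically degenerate maximum.

Fix one such orbit and let $\ell$ be its period. Let $\ell_1,\dots,\ell_p$ be the periods of the simple orbits. Consider the integers $k$ for which $(k\ell,k\ell+\ep]$ contains a multiple of $\ell_j$. If $\ell/\ell_j$ is rational and $\ep$ is small, there are none. If $\ell/\ell_j$ is irrational, they have density $\ep/\ell_j$ by equidistribution. For small $\ep$ these densities sum to less than $1$, which contradicts lemma \ref{gap}.
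\end{proof}

\begin{corollary}
Let $X$ be a smooth connected affine variety of dimension at least two with torsion first Chern class, for example a complete intersection in $\C^N$. If some contact form on its link at infinity has finitely many simple closed Reeb orbits, then $\bar\kappa(X)=-\infty$ and $X$ is uniruled.
\end{corollary}
\begin{proof}
The first assertion is theorem \ref{main}. If $\Xb$ is not uniruled, then $K_{\Xb}$ is pseudo-effective by \cite{BDPP}. So $K_{\Xb}+\ep A$ is big for every rational $\ep>0$. Since $\ep A\leq D$ for small $\ep$, this gives $\bar\kappa(X)\geq0$.
\end{proof}

\section{Appendix: Charts for Meromorphic Discs}
\label{Charts}

We prove theorem \ref{structure}. The method is that of Drinfeld \cite{Dr}, with the implicit function theorem in place of formal iteration.

\begin{lemma}\label{chart}
Every $u_0\in\Mer_l$ has a neighborhood homeomorphic to $S\times B$, where $S$ is a finite dimensional complex analytic set and $B$ is a ball in $\Hol^n$. The subset $\Mer_{l-1}$ corresponds to $S_0\times B$ for an analytic subset $S_0\subset S$. For every complex submanifold $\sigma\subset S$, the set $\sigma\times B$ is a semi-infinite submanifold. Its index is $\dim\sigma$ plus a constant depending only on the chart.
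\end{lemma}
\begin{proof}
Choose linear coordinates $(x,y)\in\C^n\times\C^{N-n}$ and polynomials $f=(f_1,\dots,f_{N-n})$ vanishing on $X$, such that $\det\partial_yf$ has no zeros on $u_0(\partial\Delta)$. A generic choice works, since vanishing at a given point has real codimension two and the loop is $C^1$. Near the loop, $X$ coincides with $\{f=0\}$.

Write $V=z^lu$ and $V_0=z^lu_0$. Multiply $f(z^{-l}V)$ by a power of $z$ to obtain a polynomial map $F(z,V)$. Near $u_0$, the set $\Mer_l$ is $\{V\in\Hol^N:F(V)=0\}$. Put
$$g=z\det\partial_yF,\qquad G=z\operatorname{adj}\partial_yF,$$
so that $G\,\partial_yF=g\cdot\mathrm{Id}$. The function $g(V_0)$ has $e\geq1$ zeros in $\Delta$, none of them on the boundary. For $V$ near $V_0$, let $q(V)$ be the monic polynomial of degree $e$ with the same zeros as $g(V)$. It depends holomorphically on $V$.

For any monic $q$ near $q_0=q(V_0)$, division with remainder gives a unique expression
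$$V=V_0+(\xi+q^3h,\ \upsilon+q^2\eta),$$
where $\xi,\upsilon$ are polynomial with $\deg\xi<3e$ and $\deg\upsilon<2e$, and $h,\eta$ have entries in $\Hol$. Set $V_1=V_0+(\xi,\upsilon)$ and $V_2=V_0+(\xi+q^3h,\upsilon)$. Let $S$ be the analytic set of those $(q,\xi,\upsilon)$ near $(q_0,0,0)$ for which
$$q\mid g(V_1),\qquad q^3\mid G(V_1)F(V_1).$$
These conditions are unchanged if $V_1$ is replaced by $V_2$. Taylor's formula gives
\begin{equation}\label{taylor}
G(V_2)F(V)=G(V_2)F(V_2)+q^2g(V_2)\,\eta+q^4\mathcal N,
\end{equation}
where $\mathcal N$ is polynomial and vanishes to second order in $\eta$. So if $F(V)=0$ and $q=q(V)$, then $(q,\xi,\upsilon)\in S$.

Conversely, let brackets denote the quotient in division with remainder, and consider the equation
$$\big[G(V_2)F(V_2)/q^3\big]+\big[g(V_2)/q\big]\,\eta+q\,\mathcal N=0 .$$
It holds at the base point. Its derivative in $\eta$ there is multiplication by $g(V_0)/q_0$, a unit of $\Hol$. So it has a unique small solution $\eta$, holomorphic in $(q,\xi,\upsilon,h)$. If $(q,\xi,\upsilon)\in S$, the divisions are exact and \eqref{taylor} gives $F(V)=0$. Moreover $q$ divides $g(V)$, so $q=q(V)$. We have found mutually inverse maps, each the restriction of a holomorphic map. In particular $\sigma\times B$ is embedded as a complex submanifold.

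On $S$ we have $q(0)=0$, so $V(0)=V_1(0)$. For $l\geq1$, the set $\Mer_{l-1}$ is given by $V(0)=0$, and this equation defines $S_0$. For $l=0$ take $S_0=\emptyset$.

Finally, trivialize $TX$ along the boundary by $dx$. The derivative in the direction of $B$ is $\dot h\mapsto z^{-l}q^3\dot h$. Its composition with $\Pi^+$ is Fredholm of index $l-3e$, and its composition with $\Pi^-$ has finite rank. So $\sigma\times B$ is semi-infinite of index $\dim\sigma+l-3e$.
\end{proof}

\begin{proof}[Proof of theorem \ref{structure}]
Cover $\Mer_l$ by countably many charts. Partition each $S$ into countably many connected complex submanifolds $\sigma$, so that $S_0$ and each irreducible component of $S$ are unions of them. The strata are the sets $\sigma\times B$. Part 1 holds because a stratum in $\Mer_l\setminus\Mer_{l-1}$ has its tangent space at $u$ inside $\Gamma_u$.

For part 2, work in a chart containing $u$. After passing to a subsequence, the $u_\nu$ lie in $S'\times B$ for one irreducible component $S'$, which is not contained in $S_0$. Then $u$ lies in a stratum with $\sigma\subset S'\cap S_0$, so $\dim\sigma<\dim S'$. Regular points of $S'$ are dense in $S'$, and the index of $\Gamma$ is locally constant on $\Mer_l\setminus\Mer_{l-1}$. So the index of $\Gamma_{u_\nu}$ is at least $\dim S'+l-3e$, which exceeds the index of $\sigma\times B$.
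\end{proof}

\section{Appendix: Degenerate Maxima}
\label{SDM}

We prove lemma \ref{gap}. The mechanism is due to Hingston \cite{Hi} and Ginzburg \cite{Gi}. For simple Reeb orbits the statement is in \cite{GHHM}, in terms of contact homology. Our orbit may be multiply covered, so we give a version of the argument that uses only the time-one map.

Let $H=h(r)$ vanish on $W$, have $h''>0$ on an interval beginning at $r=1$, and be linear afterwards. Choose its slope greater than $\ell$, and so that no integer multiple of it is a period. Let $\varphi$ be the time-one map. The orbit $\gamma$ gives an isolated embedded circle $S$ of fixed points, of action $c$, say.

A Reeb orbit of period $\ell'$ gives orbits of $kH$ of action $k\,h^*(\ell'/k)$, where $h^*$ is the Legendre transform of $h$. Since $(h^*)'=r\geq1$, it suffices to show that for large $k$ the Hamiltonian $kH$ has an action value in $(kc,kc+\ep]$.

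\subsection{Local Floer Cohomology}

We write $H_1*H_2$ for concatenation in time. We use the following standard facts about the local Floer cohomology of an isolated set of fixed points \cite{Gi,Mc}. It is invariant under deformations for which the set stays uniformly isolated. Up to a shift, it depends only on the germ of the time-one map. It is a direct summand of the Floer cohomology in a small action interval.

Suppose that $H_-\leq H_+$ agree along the orbits through $S$, and that $S$ is isolated for both. Continuation trajectories between small perturbations of these orbits have arbitrarily small energy, so they stay near the orbits. They define a local continuation map, which is the corresponding component of the global one. These maps are functorial and commute with the invariance isomorphisms. Such a map is an isomorphism if $S$ is uniformly isolated along the homotopy.

Identify a neighborhood of $S$ with a neighborhood of $S^1\times0$ in
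$$M=T^*S^1\times\C^{n-1},$$
with coordinates $(q,p,w)$. Put $\rho=\pi(p^2+|w|^2)$. Since $D\varphi$ is unipotent along $S$, there is a function $F$, defined near $S$ and vanishing on $S$, such that
$$\varphi(x)-x=X_F\Big(\frac{x+\varphi(x)}2\Big).$$
Its critical set is $S$, and $DX_F$ is nilpotent along $S$. For $0\leq t\leq1$, the function $tF$ generates in the same way a germ $\varphi_t$, with unipotent derivative along $S$. By the Hamilton--Jacobi equation, the isotopy $\varphi_t$ has Hamiltonian
$$K_t=F\circ\big(\mathrm{id}+\tfrac t2X_F\big)^{-1}.$$

For each $k$, the circle $S$ is an isolated fixed set of $\varphi_t^k$, uniformly in $0<t\leq1$. Indeed, for $x$ near a point of $S$,
$$\varphi_t^k(x)-x=\Big(\sum_{j<k}D\varphi_t^j+o(1)\Big)\big(\varphi_t(x)-x\big),$$
and the sum is invertible by unipotence.

\begin{lemma}
$F>0$ on a punctured neighborhood of $S$.
\end{lemma}
\begin{proof}
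The path $\varphi_t$ has mean index zero along $S$. Since $\gamma$ is a symplectically degenerate maximum, the local Floer cohomology of $K$ is nonzero in degree zero. The same is then true of the path stopped at any time $t>0$.

For small $t$ and $t'\leq t$ we have $|X_{K_{t'}}-X_F|\leq\frac12|X_F|$. So along an orbit of duration $t$ of any convex combination of $K$ and $F$, the vector $X_F$ varies by a small fraction of its length. Such an orbit closes up only if it lies in $S$. Hence the group is the local Floer cohomology of $tF$, which is the local Morse cohomology of $F$. For a connected isolated critical set, this is nonzero in degree zero only at a strict local minimum.
\end{proof}

\subsection{Comparison with a Model}

Fix a closed neighborhood $V$ of $S$ on which the above holds. Choose $V_1=\{\rho\leq\rho_1\}$ so that all $\varphi_t(V_1)$ lie in the interior of $\bigcap_t\varphi_t(V)$. By monotonicity, there is $\delta>0$ such that a holomorphic curve crossing the shell $\rho_1/2\leq\rho\leq\rho_1$ has area greater than $2\delta$. We may assume $\ep<\delta/2$.

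Since $n\geq2$, we can choose $\rho_0<\rho_1/2$ so that $V_0=\{\rho\leq\rho_0\}$ is displaced in $M$ by a compactly supported Hamiltonian $L$ with $\sup|L|<\ep/4$. Let $G=g(\rho)$, where $g(0)=g'(0)=0$, $g$ is strictly convex near $0$, $g'>0$ on $(0,\rho_0)$, and $g$ is a constant $g_\infty>0$ beyond $\rho_0$. We take $g$ so small and so flat at $0$ that $G\leq K_t\circ\varphi_t$ on $V$.

Let $\varphi_G^t$ be the flow of $G$. The isotopy $\varphi_t\circ\varphi_G^{-t}$ has Hamiltonian $P_t=K_t-G\circ\varphi_t^{-1}\geq0$. Cut it off outside $\bigcup_t\varphi_t(V_1)$ to obtain a Hamiltonian $P\geq0$ on $\Xh$ which vanishes on $S$. Let $\bar P_t=-P_{1-t}$, and put
$$H'=H*\bar P*0,\qquad H''=H*\bar P*P .$$
Then $H'\leq H''$. The time-one map of $H'$ agrees with that of $G$ on $V_1$. The iterates of $H''$ have the same fixed points and actions as those of $H$.

\begin{lemma}\label{inject}
For every $k$, the local continuation map at $S$ from the $k$-th iterate of $H'$ to that of $H''$ is injective.
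\end{lemma}
\begin{proof}
This is the local map from the $k$-th iterate of $G*0$ to that of $G*P$. Let $P^t$ be $P$ stopped at time $t$ and rescaled to unit time. The time-one map of $tG*P^t$ is $\varphi_t$. So $S$ stays isolated for the iterates of both $tG*0$ and $tG*P^t$, and the rank of the map between them is independent of $t\in(0,1]$.

For small $t$ we have $P^t\leq\rho/(2k)$ near $S$. Compose our map with the continuation map to the iterate of $tG*(\rho/2k)$. The composition is induced by the homotopy $tG*(s\rho/2k)$, $0\leq s\leq1$. Along this homotopy $S$ is uniformly isolated among the $k$-periodic points. The composition is therefore an isomorphism.
\end{proof}

The local Floer cohomology of $kG$ at $S$ is $H^*(S^1)$. Let $e$ be its generator of degree zero. For an interval $J\subset(-\delta,\delta)$ and large $k$, let $HF^J(kG)$ be the Floer cohomology in $M$, formed from contractible orbits. For $\ep'<\ep/2$ small enough, depending on $k$, we regard $e$ as an element of $HF^{(-\ep',\ep')}(kG)$.

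\begin{lemma}\label{dies}
For large $k$, the class $e$ maps to zero in $HF^{(-\ep',\ep)}(kG)$.
\end{lemma}
\begin{proof}
The constant orbits other than $S$ have action $-kg_\infty<-\delta$. The nonconstant contractible orbits have $p=0$ and $kg'(\rho)=j$ for a positive integer $j$. Their action is $j\rho-kg(\rho)$ and their mean index is $2(n-1)j$.

On the initial interval where $g$ is strictly convex, this action is positive. Elsewhere $g$ is bounded away from zero, so an action above $-\delta$ forces $j\to\infty$ with $k$. For large $k$ the group $HF^{(-\delta,-\ep')}(kG)$ therefore vanishes in degree one, and $e$ lifts to $HF^{(-\delta,\ep')}(kG)$.

The natural map from this group to $HF^{(-\delta+\ep/2,\,\ep'+\ep/2)}(kG)$ factors through the Floer cohomology of $kG*L$, in the interval shifted by $\ep/4$. Since $L$ displaces $V_0$, the orbits of $kG*L$ are those of $L$, with action lowered by $kg_\infty$. For large $k$ none of them lies in that interval, so the map is zero. The map to $HF^{(-\ep',\ep)}(kG)$ factors through it.
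\end{proof}

\begin{proof}[Proof of lemma \ref{gap}]
View the Floer trajectories of the $k$-th iterate of $H'$ as holomorphic strips twisted by its time-one map. That map is the identity on the shell, and the fixed points there have action $kc-kg_\infty<kc-\delta$. On the shell we may therefore use the standard complex structure and make no perturbation.

By the choice of $\delta$, a trajectory of energy at most $2\delta$ with an end in $V_0$ stays in $V_1$. The same holds in $M$. Consequently, for $J\subset(-\delta,\delta)$, the group $HF^J(kG)$ is naturally a direct summand of the Floer cohomology of the iterate of $H'$ in the interval $kc+J$.

By lemma \ref{inject}, the class $e$ has nonzero image in the Floer cohomology of the iterate of $H''$ in the interval $(kc-\ep',kc+\ep')$. By lemma \ref{dies}, this image vanishes in the interval $(kc-\ep',kc+\ep)$. So the iterate of $H''$, and hence $kH$, has an action value in $[kc+\ep',kc+\ep]$.
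\end{proof}

\end{document}
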